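\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
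\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Singular reduction of cotangent bundles]{Singular reduction of
cotangent bundles: the conjecture of Lerman, Montgomery and Sjamaar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The reduction at zero of the cotangent bundle of a proper $G$-manifold $M$,
with its Poisson algebra of smooth functions, is shown to depend only on the
orbit space $M/G$. This proves a conjecture of Lerman, Montgomery and Sjamaar.
To this end, we show that the reduced phase space of every orthogonal
representation of a compact group has a normal coordinate ring, and we extend
Schwarz's lifting theorem from vector fields to symmetric tensors of all
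degrees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The phase space of a mechanical system is the cotangent bundle of its
configuration manifold $M$. Let a Lie group $G$ act properly on $M$, and let
$J$ be the momentum map of the lifted action. If the action is free, the reduced
space $T^*M\git G:=J^{-1}(0)/G$ is the cotangent bundle of $\bar M:=M/G$. In
general both spaces are singular, and their smooth functions are defined by
\[
C^\infty(\bar M)=C^\infty(M)^G,\qquad
C^\infty(T^*M\git G)=C^\infty(T^*M)^G|_{J^{-1}(0)}.
\]
The second algebra is a Poisson algebra \cite{ACG}, and it makes $T^*M\git G$ a
stratified symplectic space \cite{SL}. One would like to call this space the
cotangent bundle of $\bar M$. However, its definition refers to $M$ and $G$, and
very different actions can have the same orbit space. In 1993, Lerman,
Montgomery and Sjamaar predicted that this does not matter.

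\begin{conjecture}[{\cite[Conjecture 3.7]{LMS}}]
Let $G$ and $G'$ act properly on $M$ and $M'$. If $M/G$ and $M'/G'$ are
diffeomorphic, then there is a homeomorphism $T^*M\git G\to T^*M'\git G'$
inducing an isomorphism of the Poisson algebras of smooth functions.
\end{conjecture}

Functions that are linear in the momenta are vector fields. For them the
question is answered by Schwarz's lifting theorem \cite{S80}: the vector fields
on $\bar M$ tangent to the strata are the push-forwards of invariant vector
fields on $M$. This theorem is a basic tool in singular reduction, for instance
in the reduction of Dirac structures by Jotz, Ratiu and \'Sniatycki \cite{JRS}.
In higher degree, two classes of actions have been understood. Chen and Ou
\cite{CO} proved the conjecture for a polar action and the action of its Weyl
group on a section, using the restriction theorem of Tevelev \cite{Te}, which
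extends that of Joseph \cite{Jo}; see also Mendes \cite{Me}. At the other
extreme are the large representations, whose orbit spaces have no boundary.
Their reduced spaces were studied by Herbig, Schwarz and Seaton \cite{HSS}, and
were recently described as affine closures of cotangent bundles by Fu and Liu
\cite{FL}. Several candidates for the cotangent bundle of an orbit space are
compared in \cite{LL}.

In this paper, we prove the conjecture for all proper actions. Theorem
\ref{main} states that the cotangent lift of any diffeomorphism of orbit spaces
extends uniquely from the regular part to an isomorphism of the reduced spaces.
It follows from Theorem \ref{lifting}, which characterizes the push-forwards of
invariant symmetric tensors of every degree in terms of $C^\infty(\bar M)$
alone. Both rest on Theorem \ref{normal}: for every orthogonal representation of
a compact group, the polynomial functions on the reduced phase space form a
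normal ring.

The main difficulty is the boundary of the orbit space. Because of it, the
complex zero level of the momentum map can have excess dimension, and its
quotient can have components that the real reduced space does not see. As in
\cite{S80}, we argue by induction, and we use the index of \cite{AVE} to locate
the simple factors responsible for this. We then need two further tools. When
the principal isotropy is finite, a vanishing theorem on crepant modifications
lets us extend functions over the extra components. When it is a torus,
Grothendieck duality for Koszul complexes gives a trace that extends invariants
from a fixed subspace. A few representations are left, and we treat them by
classical invariant theory.

Section \ref{sec:gen} collects facts on linear reduction. Representations of
small index are reviewed in Section \ref{sec:index}, and those with finite
principal isotropy are studied in Section \ref{sec:finite}. Normality is proved
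in Section \ref{sec:normal}. Section \ref{sec:main} contains the lifting
theorem, the proof of the conjecture, and an application to reduced dynamics.

\medskip
\noindent\emph{Conventions and notation.}
Manifolds are paracompact and groups need not be connected. The identity
component of $L$ is $L^0$. We write $aV$ for the sum of $a$ copies of $V$. The
\emph{moving part} of a representation of $K$ is the invariant complement of the
fixed space of $K^0$. A \emph{face} of an orbit space is a stratum of
codimension one. We abbreviate the first fundamental theorem for the classical
groups \cite{We} to FFT. In Sections \ref{sec:gen}--\ref{sec:normal}, $G$ is a
complex reductive group and varieties are complex.

\section{Generalities on linear reduction}\label{sec:gen}

\subsection{Slices and strata}
Let $(W,\omega)$ be a symplectic $G$-module with quadratic momentum map $\mu$.
Let $Z$ be the zero scheme of $\mu$ and $\cY=Z\git G$. For a closed orbit
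$Gx\subset Z$, put $L=G_x$ and $W_x=(\lie gx)^\omega/\lie gx$. The symplectic
slice theorem \cite{Lo} identifies a saturated analytic neighborhood of $Gx$ in
$W$, as a Hamiltonian $G$-manifold, with one in
$G\times_L((\lie g/\lie l)^*\oplus W_x)$. Hence $Z$ is locally
$G\times_LZ(W_x)$, and $\cY$ is locally $Z(W_x)\git L$. The connected components
of the isotropy type sets in $\cY$ are called \emph{strata}. They are symplectic
manifolds modeled on $W_x^L$, and each irreducible component of $\cY$ is a union
of strata.

Estimates of the following kind are well known; compare \cite{CB}.

\begin{lemma}\label{rank}
Let $T\subset Z$ be an irreducible subvariety lying over a stratum $\Lambda$.
Then $\omega|_T$ has rank at most $\dim\Lambda$. In particular,
$2\dim T\le\dim W+\dim\Lambda$.
\end{lemma}

\begin{proof}
By the slice theorem we may assume that $\Lambda=\{0\}$ and that $T$ is closed
and $G^0$-stable. By the Hilbert--Mumford criterion, $G^0(T\cap W^{>0})$ is dense
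in $T$, where $W^{>0}$ is the positive weight space of some one-parameter
subgroup. So a general tangent space $T_xT$ is, up to conjugation, spanned by
$\lie gx$ and vectors in $W^{>0}$. Now $W^{>0}$ is isotropic, and $\lie gx$ is
$\omega$-orthogonal to $T_xT$ because $\mu|_T=0$.
\end{proof}

\begin{lemma}\label{canonical}
The normalization $X$ of an irreducible component of $\cY$ has a symplectic form
on its smooth locus and has canonical singularities. In particular, it is
Cohen--Macaulay.
\end{lemma}

\begin{proof}
The complement of the open stratum has codimension at least two. So the
symplectic form extends to the smooth locus, and its top power $\Omega$
trivializes the canonical sheaf. It suffices to show that
$\Omega\wedge\bar\Omega$ has locally finite volume. We may assume $W^G=0$ and
$\dim X>0$. Away from the vertex, the claim follows from the slice theorem by
induction on $\dim W$. The form $\Omega$ has positive weight under dilations.
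Hence the volumes of the dyadic shells around the vertex form a convergent
geometric series.
\end{proof}

\subsection{A vanishing lemma}
We write $H^i_C$ for local cohomology with support in $C$.

\begin{lemma}\label{vanishing}
Let $X$ be an affine variety with canonical singularities and a symplectic form
on its smooth locus. Let $\lie b$ be the ideal of a union $\Sigma$ of
codimension two components of the singular locus. If $C\subset X$ is closed of
codimension at least six, then $H^i_C(\lie b)=0$ for $i\le2$.
\end{lemma}

\begin{proof}
Along each component of $\Sigma$ the variety $X$ has generically a Du Val
singularity, so we can choose one crepant divisor over that component. By
\cite[Corollary 1.4.3]{BCHM}, there is a projective crepant morphism
$\pi:X'\to X$, with $X'$ $\mathbb Q$-factorial, whose exceptional divisors are
exactly the chosen ones. Let $E$ be their sum. Choose an effective
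$\Delta\sim_{\mathbb Q}-\varepsilon E$ with $(X',\Delta)$ klt, and replace $X'$ by a
minimal model of this pair over $X$ \cite[Theorem 1.2]{BCHM}. Then $-E$ is
$\pi$-nef. No component of $E$ has been contracted, since $-E$ was ample over
the generic points of $\Sigma$.

By the Kawamata--Viehweg theorem \cite[Theorem 1-2-5]{KMM}, we have
$R\pi_*\cO(-E)=\lie b$. Hence $H^i_C(\lie b)=H^i_{\pi^{-1}(C)}(X',\cO(-E))$. The
sheaf $\cO(-E)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM}. So it suffices to
show that $\pi^{-1}(C)$ has codimension at least three.

This is the usual semismallness argument; compare \cite{Ka}. Suppose that a
component $T$ of $\pi^{-1}(C)$ has codimension at most two. At a general point
of $T$, the variety $X'$ has a quotient singularity. In an orbifold chart the
two-form is symplectic, so its restriction to the preimage of $T$ has rank at
least $\dim X-4$. By the functoriality of the pull-back of reflexive forms on
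klt spaces \cite{Ke}, this restriction is generically pulled back from $\pi(T)$.
Its rank is therefore at most $\dim X-6$, a contradiction.
\end{proof}

\subsection{Orthogonal representations}
From now on, $K$ is a compact group acting orthogonally, with finite kernel, on
a Euclidean space $V$. We put
\[
G=K_\C,\qquad R=\C[V_\C]^G,\qquad Q=\Spec R,\qquad d=\dim Q.
\]
The slice representations at closed orbits in $V_\C$ are the complexifications
of the slice representations of $V$, and the strata of $V/K$ are Zariski dense
in the Luna strata of $Q$ \cite[\S5]{S80}. We take $W=T^*V_\C=V_\C\otimes\C^2$, so
that $\mu(v,w)(\xi)=\langle\xi v,w\rangle$. The group $\SL_2$ acts on the factor
$\C^2$, with Hamiltonians $\langle v,v\rangle$, $\langle v,w\rangle$,
$\langle w,w\rangle$. Let $Z_\R=Z\cap(V\oplus V)$ and
\[
A=A(V,K)=\C[W]^G|_{Z_\R},\qquad Y=Y(V,K)=\Spec A.
\]

The pairs $(v,\nabla p(v))$, with $v$ principal and $p\in\R[V]^K$, form the part
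of $Z_\R$ over the principal orbits. \emph{This part is dense in $Z_\R$.} Indeed,
by the slice theorem it suffices to approximate a point $(0,w)$. The linear
space $(\lie kw)^\perp$ meets every orbit, so it contains a principal point $v$,
and $(\varepsilon v,w)\in Z_\R$.

Over the principal stratum $Q_{\rm pr}$, the scheme $\cY$ is $T^*Q_{\rm pr}$. It
follows that $Y$ is the closure of $T^*Q_{\rm pr}$, which is the only component
of $\cY$ dominating $Q$. By Luna's slice theorem \cite{Lu1}, the maps
$\cY\to Q$ and $Y\to Q$ are, \'etale locally on $Q$, the corresponding maps for
the slice representations. Also, $A(V,K)=A(V,K^0)^K$.

Let $\hat K\subset\mathrm O(V)$ be the group of all isometries preserving each
$K$-orbit. The elements of $A$ are $\hat K$-invariant on the dense set above, so
averaging gives $A(V,K)=A(V,\hat K)$.

\begin{example}\label{ex:one}
Let $V^K=0$ and $d=1$. Then $Z_\R$ consists of the pairs $(xe,ye)$ with $e$ a unit
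vector. In terms of $r=x^2$ and its conjugate momentum $p_r=y/2x$, we have
$A=\C[x^2,xy,y^2]=\C[r,rp_r,rp_r^2]$.
\end{example}

\begin{proposition}\label{nodivisor}
No divisor of $Y$ maps into a subvariety of codimension two in $Q$.
\end{proposition}

\begin{proof}
Over the strata of codimension at most one, $Y\to Q$ is equidimensional by
Example \ref{ex:one}. Passing to a slice, we may assume that $V^K=0$, that
$d\ge2$, and that a prime divisor $D$ lies over $0\in Q$.

Let $Y_1\subset Y$ be the set of classes of pairs $(v,w)$ such that $sv+tw$ lies
in the null cone for some $(s,t)\neq0$. It is closed and $\SL_2$-stable, and it
contains $D$. Let $(v,w)\in Z_\R$ be linearly independent. The real and imaginary
parts of $sv+tw\ne0$ again form a point of $Z_\R$, so $sv+tw$ has a closed orbit
by the Kempf--Ness theorem \cite{KN}. Thus $Y_1\ne Y$, and $D$ is a component of
$Y_1$. In particular, $D$ is $\SL_2$-stable.

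As $\langle v,v\rangle$ vanishes on $D$, so do all three Hamiltonians of $\SL_2$.
The divisor $D$ meets the open stratum, and there the $\SL_2$-orbits in $D$ are
tangent to its characteristic lines. An orbit of dimension at most one in an
affine $\SL_2$-variety is a point, so $\SL_2$ fixes $D$. But the fixed locus of a
reductive group in a symplectic manifold has even codimension. Hence $\SL_2$
acts trivially on $Y$, which is false.
\end{proof}

\begin{lemma}\label{restriction}
Let $\Gamma\subset\hat K$ be a closed subgroup with $KV^\Gamma=V$, and put
$A_\Gamma=A(V^\Gamma,N_{\hat K}(\Gamma))$. The restriction map $A\to A_\Gamma$ is
injective. It is bijective if $A$ is normal and $\Gamma$ is a principal isotropy
group of $\hat K$.
\end{lemma}

\begin{proof}
By equivariance of the momentum map, the real zero level for $V^\Gamma$ is
$Z_\R\cap2V^\Gamma$. It contains $(v,\nabla p(v))$ for all $v\in V^\Gamma$ and all
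invariants $p$, which gives injectivity. The map is finite by \cite{Lu2}. If
$\Gamma$ is principal, the two representations have the same quotient $Q$ by the
Luna--Richardson theorem \cite{LR}. The map is then birational as well.
\end{proof}

\section{Representations of small index}\label{sec:index}

For a simple factor $K_1$ of $K^0$, define the \emph{deficiency}
\[
\delta(V,K_1)=\tfrac12(\ind\lie g_1-\ind V_\C),
\]
where $\ind$ is the Dynkin index for $K_1$. We call $K_1$ \emph{deficient} if
$\delta>0$. The invariant quadratic form
$\beta_V(\xi)=\tr_{\lie k}\xi^2-\tr_V\xi^2$ is positive on the center of
$\lie k$. On $\lie k_1$ it is $-2\delta$ times the basic inner product. If $(N,L)$
is a slice representation, then $V\oplus\lie l\cong N\oplus\lie k$ as
$L$-modules, and hence
\begin{equation}\label{beta}
\beta_N=\beta_V|_{\lie l}.
\end{equation}
This way of using the index is due to \cite{AVE}.

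\begin{lemma}\label{nondeficient}
Suppose that $K$ has no deficient factor. Then the principal isotropy algebra is
abelian and lies in the sum of the simple factors with $\delta=0$. The slice
representation at a face is the sum of a trivial module and a module of
dimension at most three.
\end{lemma}

\begin{proof}
We have $\beta_V\ge0$, so by \eqref{beta} no slice representation has a deficient
factor. At a principal point the slice is trivial. Thus the isotropy algebra is
abelian and $\beta_V$ vanishes on it. At a face the isotropy group is transitive
on a sphere. If this sphere had dimension at least three, a simple factor would
act transitively as one of $\SO(n)$, $\SU(n)$, $\Sp(n)$, $G_2$, $\Spin(7)$,
$\Spin(9)$. All these actions are deficient, by the table below.
\end{proof}

The nonzero deficient representations of simple groups with $V^K=0$ can be read
off from the table of indices in \cite{AVE}. They are those in the following
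list for which $\delta>0$. All modules are regarded as real vector spaces,
$\Sigma$ is a nonzero sum of spin or half-spin modules, and $\Herm^0$ denotes
traceless Hermitian matrices.
\[
\begin{array}{lll}
K&V&\delta\\\hline
\SO(n),\ n\ge5&a\R^n&n-2-a\\
\SU(n),\ n\ge3&a\C^n&n-a\\
\Sp(n),\ n\ge1&a\HH^n&n+1-a\\
\SU(n),\ n\ge5&\Lambda^2\C^n\oplus a\C^n&2-a\\
\Sp(n),\ n\ge2&\Herm^0_n(\HH)\oplus a\HH^n&2-a\\
\Spin(n),\ 6\le n\le12\quad&a\R^n\oplus\Sigma&n-2-a-\frac18\dim\Sigma\\
G_2&a\R^7&4-a\\
F_4&a\R^{26}&9-3a\\
E_6&\C^{27}&6\\
E_7&\HH^{28}&6
\end{array}
\]
By triality, we count the multiples of one half-spin module of $\Spin(8)$ in the
first row. We call a deficient representation of a simple group \emph{critical}
if its principal isotropy is finite. We use three facts from the tables of
\cite{El,S78}.
\begin{enumerate}
\item[(T1)] The critical representations are those with $\delta=1$ outside the
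first row.
\item[(T2)] The invariants of a critical representation form a polynomial ring.
\item[(T3)] A critical representation other than $(\HH,\Sp(1))$ has
$d=\dim V-\dim K\ge3$ and $d>\rk K$.
\end{enumerate}

\begin{lemma}\label{disjoint}
Two deficient factors of $K$ have orthogonal moving parts, unless both are
$\Sp(k)$ and their common moving part is the matrix space $\HH^{k\times k}$.
\end{lemma}

\begin{proof}
By the table, a nontrivial irreducible module $E$ of a deficient factor occurs in
$V_\C$ at most $\dim E$ times, with equality only for $(k\HH^k,\Sp(k))$. Apply this
to both factors of a summand $E_1\otimes E_2$.
\end{proof}

\begin{lemma}\label{product}
Let $(N,L)$ be a slice representation of a critical representation. Then the
moving part of $(N,L^0)$ is a product of critical representations, and each
simple factor of $L^0$ has Dynkin index one in $K$.
\end{lemma}

\begin{proof}
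By \eqref{beta}, the form $\beta_N$ is negative definite. So $L^0$ is semisimple,
and a simple factor of Dynkin index $j$ in $K$ has deficiency $j$ on $N$. Its
principal isotropy is finite, so $j=1$ by (T1). The exception in Lemma
\ref{disjoint} has infinite principal isotropy and cannot occur.
\end{proof}

\section{Finite principal isotropy}\label{sec:finite}

In this section the principal isotropy is finite, so that $d=\dim V-\dim K$. We
write the dimension of a stratum of $\cY$ as $2(d-c)$.

\subsection{The zero level}

\begin{lemma}\label{ci}
Let $Gx\subset Z$ be a closed orbit with stabilizer $L$ over a stratum of
dimension $2(d-c)$. There is a slice representation $(N,L')$ of $V_\C$, belonging
to a stratum of $Q$ of codimension at most $c$, such that $L\subset L'$ and
\begin{equation}\label{compare}
W_x\oplus2(\lie l'/\lie l)\cong2N\quad\text{as $L$-modules}.
\end{equation}
The scheme $Z$ is a reduced complete intersection, and the preimage of the
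stratum has codimension at least $c$ in $Z$.
\end{lemma}

\begin{proof}
After conjugation, $L$ is the complexification of $L\cap K$. Take a point of
$V^{L\cap K}$ with minimal isotropy group, and let $(N,L')$ be its complexified
slice representation. By minimality, $N^L=N^{L'}$. The isomorphisms
$W\cong W_x\oplus2(\lie g/\lie l)$ and $V_\C\cong N\oplus\lie g/\lie l'$ give
\eqref{compare}. Taking $L$-invariants, we get $d-c\le\dim N^{L'}$, which is the
first claim. In particular $c\ge0$, and $L$ is finite if $c=0$.

By Lemma \ref{rank}, the preimage of the stratum has dimension at most
$\dim V+d-c=\dim W-\dim G-c$. So $Z$ is a complete intersection. It is smooth
over the strata with $c=0$, hence reduced.
\end{proof}

\begin{example}\label{hopf}
For $(\HH,\Sp(1))$, the quotient $\cY_\HH\subset\Lambda^2\C^4=\C^3\oplus\C^3$ is
the union of two quadric cones, one in each summand \cite[\S2.2]{HSS}. One cone
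is $Y$, and the other maps to $0\in Q=\C$.
\end{example}

\subsection{Critical representations}
Now let $(V,K)$ be critical. Let $C\subset\cY$ be the union of the strata with
$c\ge3$. The \emph{level} of a component of $\cY$ is the codimension of its image
in $Q$. Thus $Y$ is the only component of level zero.

\begin{lemma}\label{levels}
Near a point $y\notin C$, the space $\cY$ is a finite quotient of
$\cY_\HH^m\times\C^{2(d-m)}$ with $m\le2$. The case $m=2$ occurs only if $V$ has a
slice with moving part $(\HH^2,\Sp(1)^2)$. The two cones in each factor $\cY_\HH$
can be called lower and upper in such a way that the level of each of the $2^m$
branches is a constant plus its number of upper cones.
\end{lemma}

\begin{proof}
Let $x$, $L$ and $(N,L')$ be as in Lemma \ref{ci}. By Lemma \ref{product} and
(T3), the moving part of $N$ is the complexification of a product of at most two
copies of $(\HH,\Sp(1))$. We claim that $\lie l$ is a sum of simple factors of
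$\lie l'$. Otherwise there is a nonzero $\xi\in\lie l\cap\lie k$ in the sum of the
factors not contained in $\lie l$. On the factor in which $\xi$ is largest, it has
two opposite eigenvalues that are twice as large as any eigenvalue on $N$. By
\eqref{compare}, the corresponding eigenspaces lie in $\lie l$. Hence so does that
factor, a contradiction. Thus $\lie l=\lie{sl}_2^m$, and the first two statements
follow from \eqref{compare} and the slice theorem.

Let $\Lambda$ be the image of $\{0\}\times\C^{2(d-m)}$. We first show that
\begin{equation}\label{nilpotent}
\text{if $\Lambda$ maps to $0\in Q$, then $d\le\rk K$.}
\end{equation}
In this situation $\langle v,v\rangle$ vanishes on $\Lambda$. Since $\SL_2$
preserves the strata, all its Hamiltonians vanish there. The group
$G_0=Z_G(L^0)^0$ has rank at most $\rk K-m$. It acts locally freely on $W^{L^0}$
near $x$, with reduced tangent space $W_x^{L^0}$. Near $x$, the $\SL_2$-orbits in
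$Z\cap W^{L^0}$ are tangent to the $G_0$-orbits. Hence $x$ is fixed by the graph
of a homomorphism $\phi:\SL_2\to G_0$, and this graph acts trivially on
$W_x^{L^0}$. As modules over it,
\[
V_\C^{L^0}\otimes\C^2\cong W_x^{L^0}\oplus2\lie g_0.
\]
An element $\tau\in\SL_2$ of order four has trace zero on the left side. So
$g=\phi(\tau)$ has trace $-(d-m)$ on $\lie g_0$. This trace equals that of the
involution $g$ on the reductive algebra $\lie g_0^{g^2}$, which is at least
$-\rk G_0$ by the Iwasawa decomposition. (This is a case of Serre's bound for the
adjoint character.) We obtain \eqref{nilpotent}.

The levels of the branches do not change as we move along $\C^{2(d-m)}$. We may
therefore assume that $\Lambda$ maps into a single Luna stratum of $Q$. Replace
$(V,K)$ by the slice representation at the image of $y$, and the group by its
identity component. This preserves levels. By Lemma \ref{product}, $\cY$ becomes
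the product of a vector space and the quotients attached to some critical
representations. The hypothesis of \eqref{nilpotent} holds in each of these
factors, so each of them is $\cY_\HH$ by (T3). For such a product the last
statement is clear from Example \ref{hopf}.
\end{proof}

\begin{proposition}\label{critical}
If $(V,K)$ is critical, then $A$ is normal.
\end{proposition}

\begin{proof}
Let $\lie t_\ell\subset\C[\cY]$ be the ideal of the union $\cY_{<\ell}$ of the
components of level less than $\ell$. Let $X_\ell$ be the normalization of the
union of the components of level $\ell$, and let $\lie b_\ell\subset\C[X_\ell]$ be
the ideal of the preimage of $\cY_{<\ell}\setminus C$. There is an injection
\begin{equation}\label{graded}
\lie t_\ell/\lie t_{\ell+1}\longrightarrow\lie b_\ell.
\end{equation}
The ring $\C[\cY_\HH]$ is the direct sum of the ring of the lower cone and the
maximal ideal of the upper cone. Taking tensor products and invariants under a
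finite group, we see from Lemma \ref{levels} that \eqref{graded} is bijective
outside $C$. The same lemma shows that $\lie b_\ell$ is the ideal of a union of
codimension two components of the singular locus. By Lemmas \ref{canonical} and
\ref{vanishing}, $H^i_C(\lie b_\ell)=0$ for $i\le2$.

By Lemma \ref{ci}, $H^1_C(\C[\cY])=0$. Since $\C[\cY]/\lie t_\ell$ has no nonzero
element supported in $C$, we also have $H^1_C(\lie t_\ell)=0$. We prove
$H^2_C(\lie t_\ell)=0$ by descending induction on $\ell$. If it holds for $\ell+1$,
then $H^1_C(\lie t_\ell/\lie t_{\ell+1})=0$. So \eqref{graded} is bijective, and
the claim follows for $\ell$.

As $A=\C[\cY]/\lie t_1$, we conclude that $H^1_C(A)=0$. Thus $A$ is the ring of
functions on $Y\setminus C$. This variety is normal, because in Lemma
\ref{levels} only one branch has the lowest level.
\end{proof}

\begin{corollary}\label{face}
Let $(V,K)$ be critical, with no slice whose moving part is $(\HH^2,\Sp(1)^2)$.
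Let $L\cong\SU(2)$ be a long root subgroup. Then $A\to A(V^L,N_K(L))$ is
surjective.
\end{corollary}

\begin{proof}
An isotropy group of minimal positive dimension acts locally freely on the
sphere in the moving part of its slice, so it has rank one. By Lemma
\ref{product}, its identity component is conjugate to $L$ and this moving part is
$\HH$. Hence $V^L/N_K(L)$ has dimension $d-1$, and the general stabilizer on $V^L$
has identity component $L$. It follows that the finite map \cite{Lu2} from
$Y(V^L,N_K(L))$ to $Y$ is birational onto a subvariety $Y'$ of codimension two.

By Lemma \ref{levels} with $m\le1$, the variety $Y'$ is a component of the
singular locus, and it is normal outside $C$. Lemma \ref{vanishing} and
$H^1_C(A)=0$ give $H^1_C(\C[Y'])=0$. Thus $Y'$ is normal, and the map onto it is an
isomorphism.
\end{proof}

\section{Normality of the reduced space}\label{sec:normal}

\begin{theorem}\label{normal}
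For every orthogonal representation $V$ of a compact Lie group $K$, the ring
$A(V,K)$ is normal.
\end{theorem}

The proof occupies this section. Let $(V,K)$ be a counterexample for which
$(\dim V,\dim K)$ is lexicographically minimal. Then $V^K=0$. We may assume that
$K$ is connected and, after passing to a finite cover, that it is a product of
simple groups and a torus. Let $\tilde A\ne A$ be the normalization.

\subsection{First reductions}

\begin{lemma}\label{minimal}
\begin{enumerate}
\item If $\Gamma\subset\hat K$ is a nontrivial closed subgroup with
$KV^\Gamma=V$, then $\tilde A\subset A_\Gamma$. In particular, $A\ne A_\Gamma$.
\item If $K_1\ne K$ is a closed connected normal subgroup, then $\hat K_1$ has
trivial principal isotropy.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $A_\Gamma$ is normal by minimality, which gives (1). For (2), let
$\Gamma$ be a principal isotropy group of $\hat K_1$. The group $K$ normalizes
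$\hat K_1$. The product $K'=K\hat K_1\subset\hat K$ equals
$N_{K'}(\Gamma)\hat K_1$, since principal isotropy groups are conjugate. By
minimality and Lemma \ref{restriction}, the map
$A(V,K_1)\to A(V^\Gamma,N_{\hat K_1}(\Gamma))$ is bijective. It is equivariant under
$N_{K'}(\Gamma)$. So the preimage of an $N_{\hat K}(\Gamma)$-invariant polynomial is
$K$-invariant. Hence $A=A_\Gamma$, and $\Gamma$ is trivial by (1).
\end{proof}

\begin{lemma}\label{quaternionic}
There is no nontrivial normal subgroup $K_1=\prod\Sp(n_i)$ of $K$ whose moving
part is a sum of spaces of rectangular or traceless Hermitian quaternionic
matrices, and all of whose orbits there contain a tuple of real matrices.
\end{lemma}

\begin{proof}
Let $\Gamma=\operatorname{Aut}(\HH)$ act on the matrix entries. It normalizes
$K_1$ and fixes a point of each orbit, so it lies in a principal isotropy group
of $\hat K_1$. By Lemma \ref{minimal}(2), $K_1=K$. By the FFT, the invariants of
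$\prod\mathrm O(n_i)$ on $2V^\Gamma$ are generated by traces of words in the
matrices and their transposes. They extend to $2V$ as real parts of quaternionic
traces. Hence $A=A_\Gamma$, a contradiction.
\end{proof}

\subsection{Deficient simple groups}

\begin{proposition}\label{simple}
The group $K$ is not a deficient simple group.
\end{proposition}

\begin{proof}
By Proposition \ref{critical}, we need only consider the entries of the table
with infinite principal isotropy. Lemma \ref{quaternionic} excludes
$\Herm^0_n(\HH)$. In each remaining case we give a group $\Gamma$ as in Lemma
\ref{minimal}(1) with $A=A_\Gamma$.

\smallskip
\emph{Case 1: $V=a\F^n$ with $\F=\R,\C,\HH$ and $a<n$.} The group $\hat K$ contains
the unitary group $\mathrm U_n(\F)$. Take $\Gamma=\mathrm U_{n-a}(\F)$. The
invariants of $\mathrm U_a(\F)$ on $2V^\Gamma=2a\F^a$ are generated by Hermitian
products, and these extend.

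\smallskip
\emph{Case 2: $G_2$, and the sixth row with $n\le10$.} We embed $V$ in a critical
representation $\tilde V$ satisfying the hypothesis of Corollary \ref{face}.
Suppose that a critical $\tilde V$ has a slice with moving part
$(\HH^2,\Sp(1)^2)$. By Lemma \ref{product}, the two factors are commuting long
root subgroups. Their module $\C^2\otimes\C^2$ must occur equally often in
$\tilde V_\C$ and in $\lie g$.

There is no such pair in $G_2$, so we can take $3\R^7$. Let
$\tilde V=a\R^n\oplus\Sigma$ for $\Spin(n)$. For the roots $e_1\pm e_2$, the two
multiplicities are $a$ and $n-4$. For $n=8$, the other pairs are obtained from
this one by triality. For $n=9,10$, the other pair is $e_1-e_2$, $e_3-e_4$, with
multiplicities $\frac1{16}\dim\Sigma<4$ and $4$. So it suffices to reach
$\delta=1$ with $a<n-4$ or, if $n=8$, with at most three copies of each
eight-dimensional module. For $n=6,7$ we add spin modules, and for $n=9,10$ we
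add copies of $\R^n$. For $n=8$, the module $V$ has at most four summands, not all
isomorphic, so a suitable choice exists as well.

Let $\Gamma$ be a long root subgroup. Every point of $V\subset\tilde V$ has
infinite isotropy, so $KV^\Gamma=V$ by Lemma \ref{product}. Extend an
$N_K(\Gamma)$-invariant from $2V^\Gamma$ to $2\tilde V^\Gamma$ by projection, apply
Corollary \ref{face}, and restrict to $2V$. This gives $A=A_\Gamma$.

\smallskip
\emph{Case 3: $\SU(n)$ on $\Lambda^2\C^n$, and $E_6$ on $\C^{27}$.} These are
Hermitian Jordan triple systems of rank $m=\lfloor n/2\rfloor$ and $m=3$. Take
$\Gamma=\SU(2)^m$ and $\Gamma=\Spin(8)$, respectively. Then $V^\Gamma=\C^m$, with the
componentwise triple product. The normalizer acts by all permutations and by the
diagonal unitary matrices, which are restricted to determinant one unless $n$ is
odd.

Grade $B=\C[z,z',\bar z,\bar z']$ by giving $z,z'$ weight $1$ and $\bar z,\bar z'$
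weight $-1$. The invariants on $2V^\Gamma$ form
$\bigoplus_r\Sym^mB_r\subset B^{\otimes m}$, with only $r=0$ present if $n$ is odd.
For $u\in B_1$, the map $2V^\Gamma\to\C^m$ that applies $u$ in each coordinate is a
combination of iterated triple products. So it extends to a covariant
$2V\to V$. Hermitian products of these covariants extend the power sums that
generate $\Sym^mB_0$. Their Pfaffians, or cubic norms, extend the elements
$u^{\otimes m}$.

It remains to see that the elements $(u_1\cdots u_r)^{\otimes m}$ with $u_i\in B_1$
span $\Sym^mB_r$ for $r>0$; negative $r$ follow by conjugation. At $r$ pairwise
independent linear forms in $z,z'$, the product map $B_1^r\to B_r$ has surjective
differential. So its image is Zariski dense modulo terms of any given high
degree. The span in question is graded by degree, and is therefore everything.

\smallskip
\emph{Case 4: $F_4$ on $2\R^{26}$ or $\R^{26}$.} View $\R^{26}$ as the traceless
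Hermitian $3\times3$ octonionic matrices, and let $\Gamma=\SU(3)$ be the group
fixing the complex ones. The complexification of $2V^\Gamma$ consists of four
traceless $3\times3$ matrices $x_1,\dots,x_4$, where $x_3=x_4=0$ in the second
case. The normalizer acts by conjugation and transposition, and
$\mu=[x_1,x_2]+[x_3,x_4]$. Call a noncommutative polynomial symmetric or skew
according to its behavior under the reversal of words. By the FFT, $A_\Gamma$ is
generated by the traces of symmetric polynomials and the products of two traces
of skew ones.

Cohn's theorem \cite{Co} says that the symmetric polynomials are generated as a
unital Jordan algebra by the $x_i$ and the tetrad $t=x_1x_2x_3x_4+x_4x_3x_2x_1$.
Modulo Jordan polynomials in the $x_i$, the tetrad is alternating, and therefore
$[x_1,x_2]\mu+\mu[x_1,x_2]\equiv4t$. Thus on the zero level every symmetric
polynomial agrees with a Jordan polynomial. The latter can be evaluated on
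octonionic matrices, so its trace lies in $A$.

For symmetric $a_i$, the expression $\tr(a_1\cdots a_n-a_n\cdots a_1)$ is
alternating modulo shorter expressions of the same kind. Its alternating part
vanishes for even $n$ by cyclicity, for $n=1,5$ because the reversal is an even
permutation, and for $n\ge7$ by the Amitsur--Levitzki identity. So the traces of
skew polynomials are spanned by the alternating functions
$f(a,b,c)=\tr([a,b]c)$ with $a,b,c$ symmetric. Apply the multilinear
Cayley--Hamilton trace identity to $[a,b]$, $c$, $[a',b']$, $c'$. Apart from two
products, its terms combine into products of traces of symmetric polynomials,
and we get
\[
f(a,b,c)f(a',b',c')+f(a,b,c')f(a',b',c)\in A.
\]
Modulo $A$, the product $f(a,b,c)f(a',b',c')$ is thus alternating in all six
arguments. It is also invariant under the odd permutation exchanging the two
triples. Hence it lies in $A$.

\smallskip
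\emph{Case 5: $E_7$ on $\HH^{28}$, and $\Spin(12)$ on $\HH^{16}$.} Take the
principal isotropy groups $\Gamma=\Spin(8)$ and $\Gamma=\SU(2)^3$. In both cases
the complexification of $2V^\Gamma$ consists of four vectors
$x_1,\dots,x_4\in\C^2\otimes\C^2\otimes\C^2$, and the normalizer acts through
$\SL_2^3\rtimes S_3$. The second representation is contained in the first, so it
suffices to treat $E_7$.

For a symmetric $4\times4$ matrix $c$, let $a(c)=\sum c_{kl}\,\nu(x_k,x_l)$, where
$\nu:S^2\C^{56}\to\lie e_7$ is the polarized momentum map. On $2V^\Gamma$, this
covariant takes values $(a_1(c),a_2(c),a_3(c))$ in
$\lie e_7^\Gamma=\lie{sl}_2^3$. We have $\mu=a(c_0)$ with $c_0$ nondegenerate. The
stabilizer of the first tensor factor acts as $\SL_2\times\mathrm O_4$. Apply the
FFT for $\mathrm O_4$ and then average over $S_3$. This shows that $A_\Gamma$ is
generated by the symplectic products of the $x_k$, which lie in $A$, and the sums
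\[
[P]=\sum_{i=1}^3P\bigl(a_i(c_1),\dots,a_i(c_n)\bigr),\qquad
P\in\C[\lie{sl}_2^n]^{\SL_2}.
\]

Suppose first that $P$ vanishes on tuples in a Cartan subalgebra. Then $P$ lies
in the ideal generated by the invariants $\langle a,[b,c]\rangle$ and
$\langle a,[b,[c,e]]\rangle$. For $T=(\operatorname{ad}a)^2$ on $\lie{sl}_2$, we
have
\[
\tr(T)[b,c]=[Tb,c]+[b,Tc]+T[b,c].
\]
By polarization, Lie polynomials without linear term form a module over the
invariants. So $P$ is a sum of inner products of Lie polynomials. Evaluating
these in $\lie e_7$ shows that $[P]\in A$.

Modulo such $P$, we are left with $p_r=\sum_i\langle a_i(c),a_i(c)\rangle^r$, and it
suffices to treat $r\le3$. The Killing form gives $p_1\in A$. The class of $p_2$ in
$A_\Gamma/A$ is a quartic function of $c$. It is unchanged if a multiple of $c_0$
is added to $c$. It vanishes if $\rk c\le2$, since then $p_2$ involves only two
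vectors and extends by the Luna--Richardson theorem. In a basis in which $c_0$ is
the identity and $c$ is diagonal, the class therefore vanishes whenever two
entries of $c$ agree. A quartic vanishing on six hyperplanes is zero, so
$p_2\in A$. Finally, $\C^{56}$ is the sum of $\C^2\otimes\C^2\otimes\C^2$ and eight
copies of each factor $\C^2$. Hence $\tr a(c)^6$ is a nonzero multiple of
$5p_1^3-10p_1p_2+6p_3$, and $p_3\in A$.
\end{proof}

One more representation has to be treated directly.

\begin{lemma}\label{su4}
The pair $(V,K)$ is not $(\R^6\oplus(\C^4\otimes\C^2),\SU(4)\times\SU(2))$.
\end{lemma}

\begin{proof}
The space $W$ consists of two vectors $v,w\in\Lambda^2\C^4$ and eight spinors,
four in $\C^4$ and four in its dual. In a complete contraction, a determinant
tensor adjacent to $v$ or $w$ can be removed, because $\epsilon_{ijkl}v^{lm}$ is
proportional to $\delta^m_{[i}v_{jk]}$. By the FFT, the $\SL_4$-invariants are
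thus generated by elements of degree zero or two in the spinors, together with
two determinants of spinors. Under $\SU(2)$, these generators are scalars or
components of covariants $b_i$ with values in $\lie{sl}_2$.

Write $\C^4=E\oplus E'$, and let $\Gamma$ be the circle with weights $\pm1$ on
these two planes and $\mp1$ on $\C^2$. Then $V^\Gamma=\R^4\oplus E\oplus E'$, where
$\R^4$ is a real form of $E\otimes E'$. This space meets every orbit: bring the
$4\times2$ matrix to singular value form, and use the remaining $\SU(2)$ on $\R^6$.

The invariants of $\SL(E)\times\SL(E')$ on $W^\Gamma$ are generated by the inner
products of $v,w$ and by two-dimensional brackets of two covariants. Each
covariant is a word in $v,w$ applied to a spinor, and so extends to $W$. If one
covariant lies in $\C^4$ and the other in the dual, the bracket is their pairing.
Otherwise it has weight $\pm2$ under the center of
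$\mathrm S(\mathrm{GL}(E)\times\mathrm{GL}(E'))$. A product of two brackets of
opposite weights is a $4\times4$ determinant of covariants or a $2\times2$
determinant of pairings. Hence every element of $A_\Gamma$ extends to an
$\SL_4$-invariant.

On $W^\Gamma$ the $b_i$ take values in a Cartan subalgebra, and an element of
$N_K(\Gamma)$ changes all their signs. So $A_\Gamma$ is generated by the scalar
generators and the $\langle b_i,b_j\rangle$. Thus $A=A_\Gamma$.
\end{proof}

\subsection{Removing the deficient factors}
Let $K_1,\dots,K_s$ be the deficient factors of $K$, where possibly $s=0$. Write
$K=K_*\times\bar K$ with $K_*=\prod K_j$. By Proposition \ref{simple} and Lemma
\ref{minimal}(2), the moving part $V_j$ of $K_j$ is critical. By Lemmas
\ref{disjoint} and \ref{quaternionic}, we have $V=\bigoplus V_j\oplus V'$ with
$V'=V^{K_*}$. Lemma \ref{quaternionic} shows that $V_j$ is neither $\HH$ nor
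$\Herm^0_n(\HH)\oplus\HH^n$. It is not $(n-1)\C^n$ either, by Lemma
\ref{minimal}(2), since $\mathrm U(n)$ has the same orbits there as $\SU(n)$.

By (T2), a $\bar K$-stable minimal set of generating invariants embeds $V_j/K_j$,
with nonempty interior, in an orthogonal $\bar K$-module $\bar V_j$. Put
\[
\bar V=\bigoplus\bar V_j\oplus V'.
\]
The complexification of $\bar V$ is the quotient of $V_\C$ by $G_*=(K_*)_\C$. The
kernel of $\bar K$ on $\bar V$ is finite, since otherwise a subgroup of $K$ of
smaller dimension would have the same orbits as $K$.

\begin{lemma}\label{flavor}
Let $K'$ be a simple factor of $\bar K$ acting nontrivially on $V_j$, with
$\delta(\bar V_j,K')\ge0$. Then one of the following holds.
\begin{enumerate}
\item $K_j=\Sp(k)$ with $k\ge2$, $V_j=\HH^{k\times k}$ and
$\bar V_j=\Herm_k(\HH)$. Either $K'=\Sp(n)$ acts on the multiplicity space $\HH^k$
as $\HH^n$ plus a trivial module, or $k=2$ and $K'=\Sp(1)$ acts diagonally.
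\item $K_j=\SU(4)$, $V_j=\R^6\oplus2\C^4$, $K'=\SU(2)$, and the moving part of $K'$
in $\bar V_j$ is its adjoint representation.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $K'$ acts nontrivially on the multiplicity space $\F^a$ of some
irreducible summand of $V_j$. The quadratic invariants give
$\Herm_a(\F)\subset\bar V_j$. If $\F=\R$, this module has larger index than
$\Lambda^2\R^a\supset\lie k'$, which is impossible. If $\F=\C$, then $a\ge2$ and
$\Herm_a(\C)\supset\lie k'$, and the table leaves only (2).

Let $\F=\HH$. For $K_j=\Spin(11)$ or $\Spin(12)$, the polarizations of the quartic
invariant of a spinor span $S^4\C^2$, whose index is too large. So
$V_j=\HH^{k\times k}$, and $\bar V_j$ is a real form of $\Lambda^2\C^{2k}$. If
$\C^{2k}$ contains a nontrivial module $E\oplus E^*$, then
$\Lambda^2\C^{2k}\supset\lie g'\oplus\Lambda^2E$. This forces $E=\C^2$ and $k=2$.
Otherwise the nontrivial summands $E$ are distinct and symplectic, with
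$(\dim E-2)\ind E\le\ind\lie g'$. By \cite{AVE}, only the standard module of
$\Sp(n)$ has this property.
\end{proof}

\begin{lemma}\label{bar}
The representation $(\bar V,\bar K)$ has no deficient factor.
\end{lemma}

\begin{proof}
Such a factor $K'$ is not deficient on $V$, so it acts nontrivially on some
$V_j$. For each such $j$, we are in case (1) of Lemma \ref{flavor} with
$K'=\Sp(n)$ acting by one standard module. By the table, the moving part of $K'$
in $\bar V$ is contained in $\Herm^0_n(\HH)\oplus\HH^n$ or equals
$2\Herm^0_2(\HH)$. In both cases $K'$ moves every point to a tuple of real
matrices. Once the Gram matrix of a point of $V_j$ is real, $K_j$ moves that
point to a real matrix. So the product of $K'$ and these $K_j$ contradicts Lemma
\ref{quaternionic}.
\end{proof}

\begin{proposition}\label{infinite}
The principal isotropy of $(V,K)$ is infinite.
\end{proposition}

\begin{proof}
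Suppose that it is finite. The moving part of the slice at a face is then zero,
or $\C$ for a circle, or $(\HH,\Sp(1))$. We claim that in the last case
$\Sp(1)\subset K_*$. Otherwise the stabilizer in $K_*$ is finite. It commutes with
$\Sp(1)$, so it acts on its own slice without reflections. By (T2), it acts
trivially. Then $\bar V$ has a face with the same slice, contrary to Lemmas
\ref{nondeficient} and \ref{bar}.

The variety $Y_*=Y(V,K_*)=\prod Y(V_j,K_j)\times2V'_\C$ is normal and
Cohen--Macaulay, by Proposition \ref{critical} and Lemma \ref{canonical}. Let
$2d_*$ be its dimension. Let $\bar Z\subset Y_*$ be the zero scheme of the
$d_*-d$ components of the momentum map of $\bar K$.

Over the open set where the closed $G_*$-orbits have finite stabilizers, $\bar Z$
is an open subscheme of $Z\git G_*$, of dimension $d_*+d$. Consider a point of $Z$
over this set and over a stratum of $\cY$ with $c\le1$. By Lemma \ref{ci} and the
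claim, the group $L^0$ of that stratum is trivial or a circle. Accordingly $Z$ is
smooth there, or transversally a three-dimensional quadric cone. By Lemma
\ref{ci}, this part of $\bar Z$ is therefore normal outside codimension two.

The rest of $\bar Z$ is a finite union of irreducible varieties $T$, each
contained in a stratum of $Y_*$ of dimension at most $2d_*-2$, and each lying
over a stratum of $\cY$ of dimension at most $2d-2$. By Lemma \ref{rank}, the
symplectic form of the first stratum has rank at most $2d-2$ on $T$. So
$\dim T\le d_*+d-2$.

Thus $\bar Z$ is a complete intersection in $Y_*$, and it is normal by Serre's
criterion. Its quotient by $\bar K_\C$ is a normal cone having $Y$ as a component.
Hence it equals $Y$, and $A$ is normal, a contradiction.
\end{proof}

\subsection{The trace for a torus}
Let $S$ be the identity component of a principal isotropy group. It meets $K_*$
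in a finite group, and its image in $\bar K$ is the corresponding group for
$\bar V$. By Lemmas \ref{nondeficient} and \ref{bar}, $S$ is a torus. Its Lie
algebra $\lie s\ne0$ meets no proper ideal of $\lie k$, by Lemma
\ref{minimal}(2). Hence $\bar K$ is semisimple, and all its factors have
$\delta=0$ on $\bar V$.

\begin{lemma}\label{scalar}
Each $(V_j,K_j)$ is $(\HH^{k\times k},\Sp(k))$ for some $k\ge2$. Every nonzero
$\xi\in\lie s$ acts on the multiplicity space $\HH^k$ as a nonzero multiple of a
complex structure.
\end{lemma}

\begin{proof}
The component of $\xi$ in $\lie k_j$ is nonzero, and $V_j$ is critical. So the
component in $\bar{\lie k}$ acts nontrivially on $V_j$, and Lemma \ref{flavor}
applies to some factor $K'$. In case (2), $K'$ acts trivially outside $V_j$
because $\delta(\bar V,K')=0$. Then $K_j\times K'$ has infinite principal isotropy
and equals $K$, contrary to Lemma \ref{su4}. So we are in case (1).

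Write $\bar V=\Herm_k(\HH)\oplus V''$. There is an equivariant polynomial map
$\Pi:V''\to\Herm_k(\HH)$ whose general value is not scalar. If $\HH^k$ is
reducible under $\bar K$, take a constant projector. Otherwise $K'=\Sp(k)$, since
$\bar K$ is semisimple. Then $V''$ has index four for $K'$, so it contains $\HH^k$,
or $\Herm^0_k(\HH)$ with multiplicity at most two. Take $\Pi(u)=uu^*$ on the
isotypic component in the first case, and a projection in the second.

For a general point $(X,u)$, the matrix $X$ has distinct eigenvalues, and the
off-diagonal entries of $\Pi(u)$ in an eigenbasis of $X$ are nonzero. An element
of $\lie{sp}(k)$ commuting with both matrices is diagonal, with entries of equal
length.
\end{proof}

Put $U=\bar V_\C$ and $\bar G=\bar K_\C$. Choose a general one-parameter subgroup
of $S_\C$, and use superscripts for the sums of its weight spaces. Let
$P\subset\bar G$ be the parabolic subgroup with Lie algebra
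$\lie p=\bar{\lie g}^{\ge0}$, and put $\lie n=\bar{\lie g}^{>0}$. For $u\in U^0$,
the map $\xi\mapsto\xi u$ sends $\bar{\lie g}^{>0}$ to $U^{>0}$ and
$\bar{\lie g}^{<0}$ to $U^{<0}$. Both maps are bijective if $u$ is principal,
since the slice is then trivial and the stabilizer has weight zero. Let $p_+(u)$
and $p_-(u)$ be their determinants.

\begin{lemma}\label{jacobian}
The quotient $p_+/p_-$ is a nonzero constant. The characters $(\det\lie n)^2$ and
$(\det U^{\ge0})^2$ of $P$ are equal.
\end{lemma}

\begin{proof}
Let $f$ be a prime factor of $p_+p_-$. It is a semi-invariant of the Levi subgroup
of $P$, and its product with its complex conjugate is an invariant. So its zero
set has an image of codimension one in the quotient of $U^0$, which is finite
over $Q$. By \cite{Lu2}, the zero set thus contains a point $u$ whose
$\bar G$-orbit is closed and lies over a stratum of codimension at most one.

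Near $u$, the functions $p_\pm$ are units times the corresponding determinants
for the slice at $u$. By Lemma \ref{nondeficient}, these determinants are
constant, unless the slice has moving part $(\C^3,\SO_3)$. In that case both are
multiples of the coordinate on the axis of $S$. So $p_+/p_-$ is a unit near $u$,
and it has neither a zero nor a pole along $f=0$. This proves the first claim.
The second follows because $p_+$ and $p_-$ have the opposite weights
$(\det U^{>0}/\det\lie n)^{\pm1}$, while $U^0$ is self-dual.
\end{proof}

If $s=0$, the next lemma holds with $\cW=2U$ and $\cW^+=2U^{\ge0}$. We regard the
elements of $\tilde A$ as rational functions on $T^*Q$, and hence on the part of
the zero level in $2U$ that lies over the principal points $U_{\rm pr}$.

\begin{lemma}\label{compactify}
There are a smooth symplectic $\bar G$-variety $\cW$ and a smooth $P$-variety
$\cW^+$, containing $2U$ and $2U^{\ge0}$ as dense open sets, with the following
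properties.
\begin{enumerate}
\item $H^0(\cW,\cO)=A(V,K_*)$, and $H^i(\cW,\cO)=0$ for $i>0$.
\item The inclusion extends to a proper $P$-equivariant map $\cW^+\to\cW$.
\item The constant volume form of $2U^{\ge0}$ is regular on $\cW^+$.
\item For $F\in\tilde A$, there is a $P$-invariant regular function $F^+$ on
$\cW^+$ that agrees with $F$ at the general points of zero momentum in
$U_{\rm pr}^{\ge0}\times U^{\ge0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $\cW$ and $\cW^+$ as products. For $V'$ we take $2V'_\C$ and
$2V'^{\,\ge0}_\C$. Consider a factor $V_j=\HH^{k\times k}$. The complexification
$\Lambda^2\C^{2k}$ of $\bar V_j$ is the big cell in one family $\cX$ of maximal
isotropic subspaces of $\C^{4k}$. By the FFT, $Y(V_j,K_j)$ lies in
$\lie{so}_{4k}$. It is the image of the momentum map of $T^*\cX$, which is proper
and birational onto it. We take $T^*\cX$ as the factor of $\cW$. Then (1) follows
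from Proposition \ref{critical} and the Grauert--Riemenschneider theorem.

By Lemma \ref{scalar}, the positive weight space $E\subset\C^{4k}$ is maximal
isotropic. Let
\[
\cX^+=\{(D,\Lambda)\in\operatorname{Gr}(k,E)\times\cX\mid D\subset\Lambda\}.
\]
Its fiber $\cX_D$ over $D$ is one family of maximal isotropic subspaces of
$D^\perp/D\cong\C^{2k}$. As the factor $\cW_j^+$ of $\cW^+$, take the vector bundle
over $\cX^+$ formed by the conormal bundles of the $\cX_D$ in $\cX$. It is proper
over $T^*\cX$. The nonnegative weight space of $T^*\Lambda^2\C^{2k}$ is the
complement in $\cW_j^+$ of two prime divisors. The first, $\partial_1$, is given
by $\Lambda\cap E\ne D$. The second, $\partial_2$, is the preimage of the Schubert
divisor of the Grassmannian.

Let $a_1\partial_1+a_2\partial_2$ be the divisor of the volume form. The canonical
bundle of the conormal bundle of $\cX_D$ is the pull-back of
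\[
\omega_{\cX_D}^2\otimes\omega_{\cX}^{-1}=\cO\bigl(-2(2k-2)+(4k-2)\bigr)=\cO(2),
\]
and $\partial_1$ cuts out $\cO(1)$. So $a_1=2$. Next, consider the section of
$\cW_j^+\to\operatorname{Gr}(k,E)$ on which the covector is zero and $\Lambda$ is
the sum of $D$ and its annihilator in the negative weight space. It does not
meet $\partial_1$. Along it, the tangent bundle of $\cW_j^+$ has the graded pieces
$T\!\operatorname{Gr}$, $T^*\!\operatorname{Gr}$, $\Lambda^2(E/D)$ and $\Lambda^2D$.
Its determinant is trivial, so $a_2=0$. This proves (3).

Put $\cE=\bigoplus_j\lie{so}_{4k_j}\oplus2V'_\C$. The map $\cW\to\cE$ sends $\cW^+$
into $\cE^{\ge0}$. By Lemma \ref{minimal}(1), $F$ lies in $A_S$. By Lemma
\ref{scalar}, $V_j^S=\C^{k\times k}$, and the centralizer of $S$ in $K_j$ is
$\mathrm U(k)$. By the FFT for these groups, $F$ is represented by a polynomial on
$\cE^0$, which we may take invariant under the Levi subgroup of $P$. Let $F^+$ be
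its pull-back under $\cW^+\to\cE^{\ge0}\to\cE^0$. A point of $2U^{\ge0}$ and its
weight zero component have the same $\bar G$-invariants, which gives (4).
\end{proof}

For the adjoint representation, the complex $\tilde\cK$ below is the one used by
Ginzburg \cite{Gi} to study the isospectral commuting variety, up to an exterior
algebra factor.

\begin{proof}[End of the proof of Theorem \ref{normal}]
The map $\pi:\tilde\cW=\bar G\times_P\cW^+\to\cW$ is proper. Let $\cK$ be the Koszul
complex of the momentum map $\bar\mu:\cW\to\bar{\lie g}^*$, in nonpositive
degrees. On $\cW^+$ the momentum map takes values in $\lie n^\perp\cong\lie p$. So
it defines a section of the vector bundle on $\tilde\cW$ associated with $\lie p$.
Let $\tilde\cK$ be its Koszul complex. There is a natural map
$\cK\to R\pi_*\tilde\cK$.

A Koszul complex is self-dual up to a shift and the determinant of the bundle.
The canonical bundle of $\cW$ is trivial, and $\dim U^{<0}=\dim\lie n$ gives
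\[
\dim\tilde\cW-\dim\lie p=\dim\cW-\dim\bar{\lie g}.
\]
Hence the Grothendieck dual of the natural map is a map
$R\pi_*(\tilde\cK\otimes\mathcal L)\to\cK$ of degree zero, where
$\mathcal L=\omega_{\tilde\cW}\otimes\det\lie p$. By Lemma \ref{compactify}(1), it
induces
\[
\operatorname{Tr}:H^0(\tilde\cW,\mathcal L)\longrightarrow
\mathbb H^0(\cW,\cK)=A(V,K_*)/(\bar\mu).
\]
The restriction of $\mathcal L$ to $\cW^+$ is $\omega_{\cW^+}\otimes(\det\lie n)^2$.
By Lemmas \ref{jacobian} and \ref{compactify}(3), the constant volume form
therefore defines an invariant section $\sigma$ of $\mathcal L$.

We compute $\operatorname{Tr}(F^+\sigma)$ over $U_{\rm pr}\times U$. Since
$2U^{\ge0}$ is closed in $2U$, it is the full preimage of $2U$ in $\cW^+$. So over
this set $\pi$ factors as
\[
\bar G\times_P(U_{\rm pr}^{\ge0}\times U^{\ge0})\longrightarrow
\bar G\times_P(U_{\rm pr}^{\ge0}\times U)\longrightarrow U_{\rm pr}\times U.
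\]
The second map is proper, and its Jacobian at $[1,u,w]$ is $p_-(u^0)\neq0$. Hence
it is a finite \'etale cover, of some degree $n>0$. The first map is the embedding
cut out by the equations $\langle\xi u,w\rangle=0$ for $\xi\in\lie n$. They are
linear in $w^{<0}$, with determinant $p_+(u^0)\ne0$. Thus on the cover the
pull-back of $\cK$ is quasi-isomorphic to $\tilde\cK$, and the dual map is the
adjunction isomorphism. It follows that, for $x\in U_{\rm pr}\times U$ of zero
momentum,
\[
\operatorname{Tr}(F^+\sigma)(x)
=\pm\sum_{\pi(\tilde x)=x}\frac{p_+}{p_-}\,F^+(\tilde x).
\]
For general $x$ the right side is $\pm n(p_+/p_-)F(x)$, a nonzero constant multiple
of $F(x)$. So $F$ is the restriction of an element of $A(V,K_*)$, and averaging
over $\bar K$ gives $F\in A$. Hence $\tilde A=A$, and there is no counterexample.
\end{proof}

\begin{remark}
By Lemma \ref{canonical} and \cite[Theorem 6]{Na}, the variety $Y$ has symplectic
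singularities. Its volume form has weight $\dim Y$. This proves the conjecture
of \cite{HSS} for all unitary modules that are complexifications of real ones.
\end{remark}

\section{Singular reduction of cotangent bundles}\label{sec:main}

Now let $G$ be a Lie group acting properly on a manifold $M$. Each orbit has a
neighborhood $G\times_KV$ with $K$ compact and $V$ an orthogonal representation.
Over it, $\bar M$ is $V/K$ and $T^*M\git G$ is $Z_\R/K$, with the same smooth
functions. Let $\bar M_{\rm reg}$ be the union of the open strata. By Section
\ref{sec:gen}, $T^*\bar M_{\rm reg}$ is open and dense in $T^*M\git G$.

We use Schwarz's theorem \cite{S75} that the smooth invariants of a
representation of a compact group are smooth functions of generating polynomial
invariants. In particular, $\bar M$ is a manifold with boundary near each point
of a face.

\subsection{Lifting symmetric tensors}

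\begin{definition}\label{admissible}
A smooth section $\sigma$ of $S^qT\bar M_{\rm reg}$ is \emph{admissible} if the
following conditions hold.
\begin{enumerate}
\item For $f_1,\dots,f_q\in C^\infty(\bar M)$, the function
$\sigma(df_1,\dots,df_q)$ extends to an element of $C^\infty(\bar M)$.
\item Let $(r,s_1,s_2,\dots)$, with $r\ge0$, be boundary coordinates at a point of
a face. Then each component of $\sigma$ in which $dr$ occurs $j$ times is
divisible by $r^{\lceil j/2\rceil}$.
\end{enumerate}
\end{definition}

Condition (2) says that $\sigma$ is smooth in the coordinates $(\pm\sqrt r,s)$. It
does not depend on the choice of $(r,s)$.

\begin{lemma}\label{intrinsic}
A diffeomorphism of orbit spaces preserves the regular part, the faces and the
admissible tensors.
\end{lemma}

\begin{proof}
Consider a smooth curve in $V/K$ passing through $0$ at time $t=0$. The squared
distance to $V^K$ is smooth and nonnegative along it, hence $O(t^2)$. The same
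then holds for all homogeneous invariants of positive degree on $(V^K)^\perp$. So
the velocities of smooth curves through a point of $\bar M$ form exactly the
tangent space to its stratum. Thus diffeomorphisms preserve the codimension of
strata, and the lemma follows.
\end{proof}

\begin{theorem}\label{lifting}
For every $q\ge0$, the admissible tensors of degree $q$ on $\bar M$ are exactly the
push-forwards of the smooth $G$-invariant sections of $S^qTM$.
\end{theorem}

\begin{proof}
A push-forward clearly satisfies (1). At a face we can take for $r$ the squared
distance to the corresponding stratum of $M$. A component containing $dr$ $j$
times is then an invariant function vanishing to order $j$ on that stratum. This
is equivalent to (2).

For the converse, an invariant partition of unity reduces us to the case of
$(V,K)$. Let $p=(p_1,\dots,p_n)$ be homogeneous generators of $\R[V]^K$. We regard
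the components $\sigma(dp_{i_1},\dots,dp_{i_q})$ of an admissible tensor as smooth
functions on $V$.

Suppose first that they are polynomials. Then $\sigma$ is a regular function on
$T^*Q_{\rm pr}\subset Y$. The real faces are Zariski dense in the Luna strata of
codimension one. So, by (2) and Example \ref{ex:one}, $\sigma$ is also regular
over the generic points of these strata. By Proposition \ref{nodivisor}, it has
no pole along any divisor of $Y$. By Theorem \ref{normal}, it lies in $A$. Taking
the real part of a representative of degree $q$ in $w$, we get an invariant
polynomial lift of $\sigma$.

Now let $\sigma$ be arbitrary. Decompose the Taylor series of its components at $0$
by weight under dilations. Dilations preserve admissibility, and admissibility
is a closed linear condition on the components in the $C^\infty$ topology. By
rescaling and passing to the limit, we see inductively that each homogeneous
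term is admissible. So each term has a homogeneous polynomial lift. By Borel's
lemma and averaging, there is a smooth invariant tensor whose push-forward
differs from $\sigma$ by a tensor with flat components at $0$.

Apply this to the slice at each point of $V$. It shows that the linear system
\[
S^q(dp)\,\tau=\sigma
\]
has a formal solution $\tau$ at every point. By Malgrange's theorem
\cite[Chapter VI]{Ma}, a linear system with real analytic coefficients and smooth
right side that is formally solvable at every point has a smooth solution. The
average of such a solution over $K$ is the required lift.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $G$ and $G'$ act properly on $M$ and $M'$, and let $\varphi:M/G\to M'/G'$ be a
diffeomorphism. The cotangent lift of $\varphi$ over the regular part extends
uniquely to a homeomorphism
\[
\Phi:T^*M\git G\longrightarrow T^*M'\git G'.
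\]
This map covers $\varphi$, commutes with the scaling of covectors, and induces an
isomorphism of Poisson algebras
$\Phi^*:C^\infty(T^*M'\git G')\to C^\infty(T^*M\git G)$.
\end{theorem}

\begin{proof}
By Lemma \ref{intrinsic}, the cotangent lift
$\Phi_0:T^*\bar M_{\rm reg}\to T^*\bar M'_{\rm reg}$ is defined. A continuous
extension is unique by density, so we may work over a chart $V'/K'$ of $\bar M'$.
Choose generators $\tau_1,\dots,\tau_n$ of $\R[T^*V']^{K'}$ that are homogeneous
in the momenta. They embed $T^*V'\git K'$ as a closed subset of $\R^n$. By
\cite{S75}, its smooth functions are the restrictions of those of $\R^n$.

Each $\tau_i$ defines an admissible tensor. By Lemma \ref{intrinsic} and Theorem
\ref{lifting}, $\tau_i\circ\Phi_0$ extends to a smooth function on the part of
$T^*M\git G$ over $\varphi^{-1}(V'/K')$. Together these functions define a smooth
map to $\R^n$. By density, its image lies in $T^*V'\git K'$. So $\Phi_0$ has a smooth
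extension $\Phi$.

The same construction for $\varphi^{-1}$ gives a smooth inverse. On the dense set
$T^*\bar M_{\rm reg}$, the map $\Phi$ covers $\varphi$, commutes with scaling, and
preserves the canonical Poisson bracket. By continuity it has these properties
everywhere.
\end{proof}

By uniqueness, $\varphi\mapsto\Phi$ respects composition. The space $T^*M\git G$ is
therefore canonically attached to $\bar M$.

\begin{example}
The half-line is the orbit space of $\{\pm1\}$ on $\R$ and of $\Sp(1)$ on $\HH$.
Both reduced spaces are the cone $\R^2/\{\pm1\}$. In contrast, the quotients of the
invariant polynomials by the ideals \emph{generated} by the momentum maps differ,
by Example \ref{hopf}. So the theorem would be false for that definition of the
reduced algebra.
\end{example}

\subsection{Reduction of dynamics}
A simple mechanical system with symmetry consists of an invariant Riemannian
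metric and an invariant potential. At zero momentum, the systems that occur
depend only on the orbit space.

\begin{theorem}
In the situation of Theorem \ref{main}, let a simple mechanical system with
symmetry be given on $M'$. Then there is one on $M$ whose reduced Hamiltonian is
the pull-back by $\Phi$ of the given one. In particular, $\Phi$ conjugates the
reduced flows, and $\varphi$ is an isometry for the quotient metrics.
\end{theorem}

\begin{proof}
Pull back the potential by $\varphi$. The kinetic energy defines an admissible
tensor, whose pull-back has an invariant lift $\tau\in\Gamma(S^2TM)$ by Theorem
\ref{lifting}. Since $\Phi$ is bijective and commutes with scaling, $\tau$ is
positive on the nonzero covectors in $J^{-1}(0)$.

In a tube $G\times_KV$, choose a $K$-invariant Euclidean norm on $\lie g^*$, and
extend $|J|^2$ from $T^*M|_V$ by invariance. Adding a large multiple of this
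function makes $\tau$ positive definite near the central orbit, without changing
it on $J^{-1}(0)$. An invariant partition of unity now gives the required metric.
\end{proof}

\end{document}
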